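\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Co}{\mathscr C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Db}{\mathbf D}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
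\newcommand{\loc}{\mathrm{loc}}

\title[Embedding Lipschitz CR Structures]{Local Embedding of Lipschitz Strongly Pseudoconvex CR Structures with the Exact $\frac12$ Gain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V30 (primary) 32W10, 32T15 and 46E35 (secondary)}
\keywords{CR embedding, tangential Cauchy-Riemann equations, Lipschitz structures, H\"older-Zygmund spaces}

\begin{document}

\begin{abstract}
We prove that every Lipschitz strongly pseudoconvex CR structure of dimension $2n+1\ge5$ has a local CR embedding into $\C^{n+1}$ of class $C^{3/2}$. If the structure is of H\"older-Zygmund class $\Co^r$ with $r>1$, the embedding can be taken in $\Co^{r+1/2}$. The exponent is optimal for every $r\ge1$. This settles two questions of Gong and Webster, whose theorem needs dimension at least seven and more than three derivatives, and misses the endpoint. The proof uses a parametrix for $\dbar_b$ with Lipschitz coefficients and an iteration with increasing Carleman weights.
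\end{abstract}
\maketitle

\section{Introduction}

This paper establishes the local CR embedding theorem in the following form.

\begin{thm}\label{Thm::Main}
Let $n\ge2$ and $1\le r<\infty$. Let $M$ be a smooth manifold of dimension $2n+1$, with a strongly pseudoconvex CR structure $T^{0,1}M$ that is locally Lipschitz and of class $\Co^r$. Let $p\in M$.
\begin{enumerate}[(i)]
\item\label{Item::Main::Emb}{\normalfont(Embedding)} Some neighborhood of $p$ has an embedding $Z$ into $\C^{n+1}$ of class $\Co^{r+1/2}$ with $\ker dZ=T^{0,1}M$.
\item\label{Item::Main::Solve}{\normalfont($\frac12$ gain for $\dbar_b$)} If $f$ is a $\dbar_b$-closed $(0,1)$-form of class $\Co^r$ near $p$, then $f=\dbar_bu$ near $p$ for a function $u$ of class $\Co^{r+1/2}$.
\end{enumerate}
\end{thm}

Here $\Co^r$ is the H\"older-Zygmund class, recalled in Appendix~\ref{Section::Space}. For $r=1$ the regularity hypothesis says only that the structure is Lipschitz. Integrability is then required almost everywhere, and strong pseudoconvexity means that the Levi form is locally bounded from below by a positive constant almost everywhere (see Definition~\ref{Defn::Frame}). The Levi form need not be continuous, and nothing is assumed to be small.

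The exponent $r+\frac12$ cannot be raised.

\begin{thm}\label{Thm::Sharp}
For every $n\ge2$ and $1\le r<\infty$ there is a strongly pseudoconvex CR structure near $0\in\R^{2n+1}$, of class $C^1\cap\Co^r$, and of class $C^r$ if $r$ is an integer, which has no CR embedding of class $\Co^\sigma$ near $0$ for any $\sigma>r+\frac12$.
\end{thm}

The best previous regularity theorem is due to Gong and Webster \cite{GW12}. In dimension at least seven they embed a $C^m$ structure, $m\ge4$ an integer, by a map that is $C^a$ for all $a<m+\frac12$. They conjecture that $m\ge2$ is enough, and they suggest that $a=m+\frac12$ should be attainable. Both hold, and even $m=1$ is allowed:

\begin{cor}
Let $m\ge1$ be an integer. Every strongly pseudoconvex CR structure of class $C^m$ and dimension at least five has local CR embeddings of class $C^{m+1/2}$. The exponent $m+\frac12$ is optimal.
\end{cor}

Lipschitz structures are the abstract counterpart of $C^{1,1}$ hypersurfaces. Yao \cite{Yao24} obtained the exact $\frac12$ gain for the linear $\dbar$ problem on $C^{1,1}$ domains that are locally strongly $\C$-linearly convexifiable. Theorem~\ref{Thm::Main} reaches the same regularity in the nonlinear problem, where the ambient complex coordinates are the unknowns. The neighborhood we obtain may depend on $r$.

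\subsection{Earlier obstructions and the new ingredients}
As in \cite{Kur82,Web89,GW12}, we improve an approximate embedding $Z$ by solving a tangential Cauchy-Riemann equation whose right hand side is the error $\phi=\dbar_bZ$. Three difficulties arise.

First, nonisotropic dilations do not bring a Lipschitz structure close to the hyperquadric. Their limits are rigid structures with measurable Levi forms, for which we have no explicit kernel. At each frequency we therefore freeze only the transversal variable, and we treat the dependence on the other variables by $L^2$ estimates with exponential weights. This gives a parametrix
\[
g=\dbar_bPg+Q\dbar_bg+Sg,
\]
where $P$ and $Q$ gain exactly $\frac12$ derivative and $S$ gains $\frac18$ derivative.

Second, our approximate embeddings are bounded only in $C^{3/2}$, so the Levi forms of their images are not controlled. We keep a separate sequence of integrable Lipschitz structures on a sphere, called \textit{models}, which converge to the given structure near $p$. They serve only to solve the equation in a weak norm. Regularity is then recovered from the parametrix of the given structure, and no derivative is lost.

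Third, to pass to the sphere we must cut off $\phi$, and the resulting error is linear in $\phi$. In dimension five there is no local homotopy formula to absorb it \cite{NR89}. We measure $\phi$ with a weight $e^{\tau h}$, where $h$ is almost CR and the domain is $\{\re h>0\}$. The weight has size one near the boundary, whatever $\tau$ is. So the cutoff error stays under control when $\tau$ is raised, and shrinking the domain to $\{\re h>\sigma\}$ then gains the factor $e^{-\tau\sigma}$. With $\tau_j=j^2$ and $\sigma_j\approx j^{-3/2}$, the $j$-th error is at most $\exp(-j^{3/2})$.

\subsection{Historical remarks}
Local embedding of smooth strongly pseudoconvex structures fails in dimension three, by Nirenberg \cite{Nir74}. Boutet de Monvel \cite{BdM75} proved it on compact manifolds of dimension at least five. Without compactness it was proved by Kuranishi \cite{Kur82} in dimension at least nine and by Akahori \cite{Aka87} in dimension seven. Catlin \cite{Cat94} gave another proof, which also covers other Levi signatures. Webster \cite{Web89} used Henkin's local homotopy formula and treated structures of high finite smoothness. The loss of derivatives was reduced by Ma and Michel \cite{MM94} and turned into a gain in \cite{GW12}. None of these local theorems includes dimension five.

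For CR vector bundles over sufficiently smooth hypersurfaces of dimension at least seven, the exact $\frac12$ gain is in \cite{GW11}. For the linear $\dbar$ problem on nonsmooth strongly pseudoconvex domains see \cite{Gon19,SY25,Yao24}. For the Newlander-Nirenberg problem on domains with finitely smooth boundary see \cite{GS24}.

Several of our tools are borrowed. Domains cut out by an almost CR function go back to Kuranishi, and the dilation argument is from \cite{GW12}. Freezing coefficients for $\dbar_b$ goes back to Folland and Stein \cite{FS74}. The decay estimates of Section~\ref{Section::Rigid} use Agmon's method, applied to $\dbar$ by Christ \cite{Chr91} and Delin \cite{Del98}. Correcting a parametrix to an exact formula is a standard device, see \cite{Lei96,Yao24}. The mollifier estimate in Lemma~\ref{Lem::Glue} is that of Constantin, E and Titi \cite{CET94}.

\subsection{Organization and notation}
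Section~\ref{Section::Rigid} treats rigid structures, and Section~\ref{Section::PM} builds the parametrix from them. In Section~\ref{Section::Compact} we solve $\dbar_b$ on models. In Section~\ref{Section::Glue} we normalize the structure and show how to improve a model. Section~\ref{Section::Weight} contains the weighted estimate, and Section~\ref{Section::Proof} the proof of Theorem~\ref{Thm::Main}. Appendix~\ref{Section::Space} collects facts on function spaces, and Appendix~\ref{Section::Sharp} proves Theorem~\ref{Thm::Sharp}.

Points of $\R^{2n+1}=\C^n\times\R$ are written $(z,t)$. We put $U_\kappa=\{|z|<\kappa,\ |t|<\kappa\}$ and $\partial'=(\partial_{z_1},\dots,\partial_{z_n},\partial_t)$. We write $\|\cdot\|_s$ for the $\Co^s$ norm if $s\ne0$, and $\|\cdot\|_0$ for the \textit{sup norm}. For $f$ defined on an open set $D$, $\|f\|_{s,D}$ is the infimum of $\|\tilde f\|_s$ over all extensions $\tilde f$. The operator $\Mc_\delta$ is convolution with $\delta^{-2n-1}\varrho(\cdot/\delta)$, where $\varrho\ge0$ is smooth, even, supported in the unit ball and of integral one. The notation $x\lesssim y$ means $x\le Cy$.

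\begin{defn}\label{Defn::Frame}
A \textit{frame} is a system $X=(X_1,\dots,X_n)$ of vector fields
\[
X_\alpha=\partial_{\bar z_\alpha}+\sum_\beta a_{\alpha\beta}\partial_{z_\beta}+b_\alpha\partial_t
\]
with locally Lipschitz coefficients, where the matrix $a$ has operator norm at most $\frac12$. We identify $X$ with its coefficient matrix $(a,b)$ when we take norms, derivatives or averages. The \textit{Levi matrix} $\ell$ is the Hermitian matrix defined almost everywhere by
\[
[\bar X_\alpha,X_\beta]\equiv-i\ell_{\alpha\beta}\partial_t\mod X_1,\dots,X_n,\bar X_1,\dots,\bar X_n.
\]
The frame is \textit{$A$-admissible} on an open set if almost everywhere on that set
\[
|X|+|\nabla X|\le A,\qquad \ell\ge A^{-1}I,\qquad[X_\alpha,X_\beta]=0\text{ for all }\alpha,\beta.
\]
\end{defn}

We use repeatedly that $\ell$ is real linear in $\nabla X$, with coefficients that are smooth functions of $X$. In coordinates where $T^{0,1}_pM$ is spanned by the $\partial_{\bar z_\alpha}$, the bundle $T^{0,1}M$ is spanned near $p$ by a unique frame. The hypotheses of Theorem~\ref{Thm::Main} say that this frame has $\Co^r$ coefficients and is $A$-admissible near $p$ for some $A$, after replacing $t$ by $-t$ if necessary. In terms of the frame, $\dbar_b$ is
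\[
\dbar_X=\sum_\alpha d\bar z_\alpha\wedge X_\alpha,
\]
acting on the coefficients of forms $\sum g_Id\bar z^I$. It is defined on continuous forms by $c\,\partial g=\partial(cg)-(\partial c)g$.

\section{Uniform Estimates on Rigid Structures}\label{Section::Rigid}

We begin with coefficients that do not depend on $t$. The hypothesis $n\ge2$ enters through the negative frequencies in \eqref{Eqn::Bochner}.

\begin{prop}\label{Prop::Rigid}
Let $\omega\in C_c^\infty(\R\setminus\{0\})$ and $A,R\ge1$. Let $b=\sum b_\alpha(z)d\bar z_\alpha$ be a bounded Lipschitz form on $\C^n$ with $|\nabla b|\le A$. Suppose that
\[
|\dbar_zb|\le\eta,\qquad\ell:=\big(i\partial_{z_\alpha}b_\beta-i\partial_{\bar z_\beta}\bar b_\alpha\big)\ge A^{-1}I\qquad\text{a.e. on }\{|z|<2R\}.
\]
Put $\Db=\dbar_z+b\wedge\partial_t$. There are linear operators $P^0$ and $Q^0$, acting on bounded compactly supported $(0,1)$-forms and $(0,2)$-forms on $\C^n\times\R$ respectively, with the following properties.
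\begin{enumerate}[(i)]
\item\label{Item::Rigid::Bdd} $P^0$, $\partial_tP^0$ and $Q^0$ are bounded in sup norm by $C$.
\item\label{Item::Rigid::Err} If $F$ is a Lipschitz $(0,1)$-form supported in $\{|z|\le R/2\}\times I$, where $I$ is a bounded interval, then
\[
\|\omega(-i\partial_t)F-\Db P^0F-Q^0\Db F\|_0\le C|I|(\eta+e^{-R/C})\|F\|_0.
\]
\end{enumerate}
The constant $C$ depends only on $n$, $A$ and $\omega$.
\end{prop}

\begin{proof}
In this proof $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\C^n)$. For $\xi\in\supp\omega$, the Fourier transform in $t$ turns $\Db$ into $D=\dbar_z+i\xi b\wedge$. Write $z_\alpha=x_{2\alpha-1}+ix_{2\alpha}$ and $2b_\alpha=\beta_{2\alpha-1}+i\beta_{2\alpha}$ with $\beta$ real, and set
\[
\nabla_k=\partial_{x_k}+i\xi\beta_k,\qquad\nabla''_\alpha=\partial_{\bar z_\alpha}+i\xi b_\alpha,\qquad\nabla'_\alpha=\partial_{z_\alpha}+i\xi\bar b_\alpha.
\]

\textit{Step 1: the spectral gap.} We have $(\nabla''_\alpha)^*=-\nabla'_\alpha$ and $[\nabla'_\alpha,\nabla''_\beta]=\xi\ell_{\alpha\beta}$. For a $(0,1)$-form $g\in H^1$, integration by parts gives
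\begin{equation}\label{Eqn::Bochner}
\|Dg\|^2+\|D^*g\|^2=\|\nabla''g\|^2+\xi\int\ell(g,g)=\|\nabla'g\|^2-\xi\int\big(|g|^2\tr\ell-\ell(g,g)\big),
\end{equation}
where $\ell(g,g)=\sum\ell_{\alpha\beta}g_\alpha\bar g_\beta$. This identity does not use $\dbar_zb=0$. Choose a smooth $V\ge0$, bounded together with its gradient by a constant, that vanishes for $|z|\le R$ and equals a large constant for $|z|\ge2R$. Let $\Lc=DD^*+D^*D+V$ on $(0,1)$-forms. Averaging the two expressions in \eqref{Eqn::Bochner},
\begin{equation}\label{Eqn::Magnetic}
\Lc=-\tfrac14\sum_k\nabla_k^2+\xi\Lambda+V,
\end{equation}
where $\Lambda(z)$ is a bounded Hermitian matrix. For $\xi>0$ use the first expression in \eqref{Eqn::Bochner}. For $\xi<0$ use the second, noting that $|g|^2\tr\ell-\ell(g,g)\ge(n-1)A^{-1}|g|^2$ for $|z|<2R$. In both cases $(\Lc g,g)\gtrsim\|g\|^2$, and then \eqref{Eqn::Magnetic} gives
\begin{equation}\label{Eqn::Coercive}
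(\Lc g,g)\gtrsim\|g\|^2+\sum_k\|\nabla_kg\|^2.
\end{equation}
So $G=\Lc^{-1}$ exists. It maps $H^{-1}$ to $H^1$ and $L^2$ to $H^2$, and it depends smoothly on $\xi$ because $b$ is bounded.

\textit{Step 2: pointwise decay.} We claim that there is a $\gamma>0$ such that each of the operators $T=G,\ \nabla_kG,\ G\nabla_k$ satisfies
\begin{equation}\label{Eqn::Decay}
|Tf(z_0)|\lesssim\sup_ze^{-\gamma|z-z_0|}|f(z)|,\qquad f\in L^2\cap L^\infty,\quad z_0\in\C^n.
\end{equation}
Subtracting $\beta(z_0)$ from $\beta$ conjugates all our operators by $e^{i\xi\beta(z_0)\cdot(x-x_0)}$, where $x_0$ stands for $z_0$ in real coordinates. On $\C^n\times\R$ this is a shear in $t$, which preserves sup norms. Hence, when estimating at $z_0$, we may assume
\begin{equation}\label{Eqn::Gauge}
|\beta(z)|\lesssim|z-z_0|.
\end{equation}
Let $w=G(f_0+\sum\nabla_kf_k)$ and $\varpi=e^{-2\gamma|z-z_0|}$. By \eqref{Eqn::Magnetic},
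\[
\re(\Lc w,\varpi^2w)=(\Lc(\varpi w),\varpi w)-\gamma^2\|\varpi w\|^2.
\]
For small $\gamma$, \eqref{Eqn::Coercive} now gives
\[
\|\varpi w\|\lesssim\sum_{k\ge0}\|\varpi f_k\|\lesssim\sum_{k\ge0}\sup_ze^{-\gamma|z-z_0|}|f_k|.
\]
On $B(z_0,2)$ the operator $\Lc$ is $-\frac14\Delta$ plus lower order terms with uniformly bounded coefficients. Interior $L^p$ estimates for the Laplacian bound $w$ in $W^{1,p}(B(z_0,1))$ by the same right hand side, for every $p<\infty$. If only $f_0$ is present, they bound $w$ in $W^{2,p}(B(z_0,1))$. Sobolev embedding proves \eqref{Eqn::Decay}.

\textit{Step 3: the operators.} With $\hat F$ the Fourier transform in $t$, define
\[
P^0F=\frac1{2\pi}\int e^{it\xi}\omega(\xi)\,D^*G\hat F(\cdot,\xi)\,d\xi,\qquad Q^0F=\frac1{2\pi}\int e^{it\xi}\omega(\xi)\,GD^*\hat F(\cdot,\xi)\,d\xi.
\]
Fix $z_0$ and assume \eqref{Eqn::Gauge}. We have $\partial_\xi\nabla_k=i\beta_k$ and $\partial_\xi G=-G(\partial_\xi\Lc)G$. Up to a bounded matrix independent of $\xi$, the operator $\partial_\xi\Lc$ equals $-\frac i2\sum\beta_k\nabla_k$, and it also equals $-\frac i2\sum\nabla_k\beta_k$. Use the first form for $D^*G$ and the second for $GD^*$. Then the $\xi$-derivatives of order at most two of these operators are finite sums of products of $G$, $\nabla_kG$, $G\nabla_k$ and multipliers of size $O((1+|z-z_0|)^2)$. By \eqref{Eqn::Decay}, the operators $G$, $\nabla_kG$, $G\nabla_k$ are bounded for each norm $\sup_z(1+|z-z_0|)^{-m}|f(z)|$. Therefore
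\[
|\partial_\xi^j(D^*G)f(z_0)|\lesssim\|f\|_0,\qquad|\partial_\xi^j(GD^*)f(z_0)|\lesssim\|f\|_0,\qquad j\le2.
\]
Insert $\hat F(\cdot,\xi)=\int e^{-it'\xi}F(\cdot,t')dt'$ in the definitions and integrate by parts twice in $\xi$. This gives $|P^0F(z_0,t)|\lesssim\int(1+|t-t'|)^{-2}\|F\|_0dt'$. The same bound holds for $\partial_tP^0$ and $Q^0$, which proves \ref{Item::Rigid::Bdd}.

\textit{Step 4: the error.} Let $f=\hat F(\cdot,\xi)$ and $w=Gf$. Let $N=D^2=i\xi\,\dbar_zb\wedge$, a multiplication operator. For a test form $\psi$ put $w'=G\psi$. Then
\begin{align*}
(D^*Dw-GD^*Df,\psi)&=(D^*Dw,\Lc w')-(\Lc w,D^*Dw')\\
&=(Dw,ND^*w')-(ND^*w,Dw')+(Dw,\dbar V\wedge w')-(\dbar V\wedge w,Dw').
\end{align*}
Since $f-DD^*w=D^*Dw+Vw$, it follows that
\[
f-DD^*Gf-GD^*Df=Vw+GD(N^*Dw)-GD^*(ND^*w+\dbar V\wedge w)+G\big((\dbar V\wedge)^*Dw\big).
\]
For $|z|<R$ we have $V=0$ and $|N|\lesssim\eta$. For $|z|\ge R$, \eqref{Eqn::Decay} gives $|w|+\sum|\nabla_kw|\lesssim e^{-\gamma R/2}\|f\|_0$. By \eqref{Eqn::Decay} again, the right hand side is $O((\eta+e^{-\gamma R/2})\|f\|_0)$. As $\|f\|_0\le|I|\|F\|_0$, integration in $\xi$ proves \ref{Item::Rigid::Err}.
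\end{proof}

\section{A Parametrix for Lipschitz CR Structures}\label{Section::PM}

In this section $X$ is a frame on $\R^{2n+1}$ with $\|X\|_r+\|\nabla X\|_0\le A$, which is $A$-admissible on an open set $\Omega$. We fix $\chi\in C_c^\infty(\Omega)$ and write $\dbar=\dbar_X$. Constants may depend on $n,r,A,\Omega,\chi$, but not otherwise on $X$.

\begin{lem}\label{Lem::Dyadic}
For every $\lambda\ge1$ there are linear operators $P_\lambda,Q_\lambda$, bounded in sup norm by $C\lambda^{-1/2}$, such that
\[
\|\chi f-\dbar P_\lambda f-Q_\lambda\dbar f\|_0\lesssim\lambda^{-1/8}\|f\|_0
\]
for every bounded $(0,1)$-form $f$ with spectrum in the annulus of radii $\lambda/2$ and $2\lambda$.
\end{lem}

\begin{proof}
For bounded $\lambda$ take $P_\lambda=Q_\lambda=0$. Let $\lambda$ be large and $\|f\|_0=1$, so that $|\nabla f|\lesssim\lambda$. All $O(\cdot)$ below refer to the sup norm.

Put $\rho=\lambda^{-3/8}$. Write $\chi$ as a sum of smooth functions $\theta$, each supported in a ball $B(y,\rho)$, with $|\theta|\lesssim1$ and $|\nabla\theta|\lesssim\rho^{-1}$, so that the doubled balls have bounded overlap. It is enough to treat one term $\theta f$, provided that the outputs of the operators are supported in $B(y,2\rho)$.

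Choose affine coordinates centered at $y$, again called $(z,t)$, with the same vector field $\partial_t$ and with $X_\alpha(y)=\partial_{\bar z_\alpha}$. The change is uniformly bi-Lipschitz. We transform the coefficients of forms as scalars. Now
\[
X_\alpha=\partial_{\bar z_\alpha}+e_\alpha\cdot\nabla_z+b_\alpha\partial_t,
\]
where $\nabla_z$ is the real gradient in $z$, and $e,b$ are uniformly Lipschitz and vanish at $0$. Fix $C_1$ with $B(y,2\rho)\subset U_{C_1\rho}$. Applying $[X_\alpha,X_\beta]$ and $[\bar X_\alpha,X_\beta]$ to the function $t$ gives
\begin{equation}\label{Eqn::Frozen}
|\dbar_zb|\lesssim\rho,\qquad\big(i\partial_{z_\alpha}b_\beta-i\partial_{\bar z_\beta}\bar b_\alpha\big)\ge(2A)^{-1}I\qquad\text{a.e. on }U_{4C_1\rho}.
\end{equation}
Let $\Gamma$ be the Fourier multiplier in $z$ with symbol $\gamma(\lambda^{-3/4}\zeta)$, where $\gamma\in C_c^\infty(\C^n)$ equals $1$ near $0$. For a Lipschitz function $c$, the commutator $[\Gamma,c]$ has norm $O(\lambda^{-3/4}\|\nabla_zc\|_0)$. We treat $(1-\Gamma^2)f$ and $\Gamma^2f$ separately.

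\textit{The elliptic part.} Let $\Ec=-4\dbar_z^*\Delta_z^{-1}(1-\Gamma^2)$, so that $1-\Gamma^2=\dbar_z\Ec+\Ec\dbar_z$. This is a convolution in $z$ whose kernel $k$ satisfies $\int|k|\lesssim\lambda^{-3/4}$ and $\int|z||k|\lesssim\lambda^{-3/2}$. On $\supp\theta$, both $(\dbar-\dbar_z)\Ec f$ and $\Ec(\dbar-\dbar_z)f$ are therefore $O(\rho\lambda\cdot\lambda^{-3/4})=O(\lambda^{-1/8})$. Also $(\dbar\theta)\Ec f=O(\lambda^{-3/8})$. Thus
\begin{equation}\label{Eqn::Elliptic}
\theta(1-\Gamma^2)f=\dbar(\theta\Ec f)+\theta\Ec\dbar f+O(\lambda^{-1/8}).
\end{equation}

\textit{The characteristic part.} Use a partition of unity in $t$ to write $\theta$ as a sum of functions $\vartheta$, each supported in a slab of thickness $\lambda^{-3/4}$. Choose $\tilde\vartheta$ equal to $1$ on $\supp\vartheta$ and supported in $B(y,2\rho)\cap\{t\in I\}$, where $|I|\approx\lambda^{-3/4}$. We arrange that these supports have bounded overlap and that
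\[
|\nabla_z\vartheta|+|\nabla_z\tilde\vartheta|\lesssim\lambda^{3/8},\qquad|\partial_t\vartheta|+|\partial_t\tilde\vartheta|\lesssim\lambda^{3/4}.
\]
Since $|b|\lesssim\rho$ on the supports, $\dbar\vartheta$ and $\dbar\tilde\vartheta$ are $O(\lambda^{3/8})$.

Let $b^0(z)$ be the average of $b(z,t)$ over $t\in I$, and let $\Db=\dbar_z+b^0\wedge\partial_t$. The form $b^0$ inherits \eqref{Eqn::Frozen}. On $\supp\tilde\vartheta$,
\begin{equation}\label{Eqn::Compare}
|(\dbar-\Db)u|\lesssim\lambda^{-3/8}|\nabla_zu|+\lambda^{-3/4}|\partial_tu|.
\end{equation}
The spectrum of $\Gamma f$ lies in a set where the variable $\xi$ dual to $t$ satisfies $|\xi|\approx\lambda$. Fix $\omega\in C_c^\infty(\R\setminus\{0\})$, independent of $\lambda$, with $\omega(\xi/\lambda)=1$ there. Apply Proposition~\ref{Prop::Rigid} in the variables $(\lambda^{1/2}z,\lambda t)$, with $R=2C_1\lambda^{1/8}$, $\eta\approx\rho$ and an interval of length $\approx\lambda^{1/4}$. In the present variables we obtain operators $P^0,Q^0$ of norm $O(\lambda^{-1/2})$, with $\partial_tP^0$ of norm $O(\lambda^{1/2})$. Put
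\[
F=\vartheta\,\Gamma f,\qquad u=P^0F.
\]
Commuting $\vartheta$ with $\omega(-i\partial_t/\lambda)$ costs $O(\lambda^{-1/4})$, and $\lambda^{1/4}\rho=\lambda^{-1/8}$. Hence
\[
F=\Db u+Q^0\Db F+O(\lambda^{-1/8}).
\]
We apply $\tilde\vartheta\,\Gamma$ to this identity and examine each term.
\begin{itemize}
\item We have $\tilde\vartheta\,\Gamma F=\vartheta\,\Gamma^2f+O(\lambda^{-3/8})$.
\item By \eqref{Eqn::Compare}, $\Db F=\dbar F+O(\lambda^{3/8})$. Since $[\dbar,\Gamma]f=O(\lambda^{1/4})$, we get $\Db F=\vartheta\,\Gamma\dbar f+O(\lambda^{3/8})$. Thus $Q^0\Db F=Q^0\vartheta\,\Gamma\dbar f+O(\lambda^{-1/8})$.
\item We have $[\Gamma,\Db]u=O(\lambda^{-3/4}\lambda^{1/2})$. Also $\Gamma u=O(\lambda^{-1/2})$, $\nabla_z\Gamma u=O(\lambda^{1/4})$ and $\partial_t\Gamma u=O(\lambda^{1/2})$. By \eqref{Eqn::Compare}, $\tilde\vartheta\,\Gamma\Db u=\dbar(\tilde\vartheta\,\Gamma u)+O(\lambda^{-1/8})$.
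\end{itemize}
We conclude that
\begin{equation}\label{Eqn::Char}
\vartheta\,\Gamma^2f=\dbar\big(\tilde\vartheta\,\Gamma P^0\vartheta\,\Gamma f\big)+\tilde\vartheta\,\Gamma Q^0\vartheta\,\Gamma\,\dbar f+O(\lambda^{-1/8}),
\end{equation}
with every term supported in $\supp\tilde\vartheta$. Summing \eqref{Eqn::Char} over the slabs, adding \eqref{Eqn::Elliptic}, and summing over the balls proves the lemma.
\end{proof}

\begin{prop}\label{Prop::PM}
There are linear operators $P,Q,S$ such that
\begin{equation}\label{Eqn::PM}
\chi g=\dbar Pg+Q\dbar g+Sg
\end{equation}
for all bounded continuous $(0,1)$-forms $g$. The operators $P$ and $Q$ satisfy $\|\cdot\|_s\to\|\cdot\|_{s+1/2}$ bounds for all $s\neq-\frac12$, and
\[
\|Sg\|_{\min(s+1/8,\,r)}\lesssim\|g\|_s,\qquad0\le s\le r.
\]
\end{prop}

\begin{proof}
Let $\Delta_j,\tilde\Delta_j$ be the Littlewood-Paley operators of Appendix~\ref{Section::Space}. Write $P_j,Q_j$ for the operators of Lemma~\ref{Lem::Dyadic} with $\lambda=2^j$, taken to be zero for $j=0$. Put $S_j=\chi-\dbar P_j-Q_j\dbar$, and define
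\[
P=\sum_j\tilde\Delta_jP_j\Delta_j,\qquad Q=\sum_j\tilde\Delta_jQ_j\Delta_j.
\]
Their bounds follow from \ref{Item::Space::LP}. With $u_j=P_j\Delta_jg$, \eqref{Eqn::PM} holds for
\[
Sg=\sum_j(1-\tilde\Delta_j)(\chi\Delta_jg)+\sum_j\tilde\Delta_jS_j\Delta_jg+\sum_j\tilde\Delta_jQ_j[\dbar,\Delta_j]g+\sum_j[\tilde\Delta_j,\dbar]u_j.
\]
Let $\|g\|_s=1$. In the $j$-th term of the first sum only the frequencies of $\chi$ above $2^{j-2}$ contribute, so that sum is bounded in every $C^k$. The second sum is bounded in $\Co^{s+1/8}$ by Lemma~\ref{Lem::Dyadic}. The third is bounded in $\Co^{s+1/4}$, by Lemma~\ref{Lem::Comm}~\ref{Item::Comm::LP} with the index $\max(s-\frac14,0)$.

The $j$-th term of the fourth sum is $O(2^{-j(s+1/2)})$ by Lemma~\ref{Lem::Comm}~\ref{Item::Comm::Basic}. For $k\ge j+7$,
\[
\|\Delta_k[\tilde\Delta_j,\dbar]u_j\|_0=\|\Delta_k\dbar\tilde\Delta_ju_j\|_0\lesssim2^{-kr}2^{j(1/2-s)},
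\]
because only frequencies $\approx2^k$ of the coefficients contribute. So $\Delta_k$ of the fourth sum is bounded by a constant times
\[
2^{-k(s+1/2)}+2^{-kr}\sum_{j\le k}2^{j(1/2-s)}\lesssim2^{-k\min(s+1/4,\,r)},
\]
where we used $r\ge1$.
\end{proof}

The parametrix lets us pass from a sup norm bound to a $\Co^r$ bound, also in the presence of a weight.

\begin{cor}\label{Cor::Smooth}
Let $D'\subset D\subset\{\chi=1\}$ be open sets, $h\in C^1(D)$ and $K\ge2$. Suppose that $\dist(D',D^c)\ge1/K$ and $\|\dbar h\|_{r,D}\le K$. Let $\phi$ be a $\dbar$-closed $(0,1)$-form on $D$ with $\|e^h\phi\|_{r,D}<\infty$. Then there is a function $v$ on $\R^{2n+1}$ such that
\[
\|v\|_{s+1/2}\le K^C\|e^h\phi\|_{s,D}\quad\text{for }s=\tfrac34\text{ and }s=r,\qquad\big\|e^h\big(\phi-\dbar(e^{-h}v)\big)\big\|_{r,D'}\le K^C\|e^h\phi\|_{0,D}.
\]
\end{cor}

\begin{proof}
Let $m=\lceil8r\rceil$. Choose open sets $D=D_0\supset\dots\supset D_m\supset D'$ and cutoffs $\chi_k\in C_c^\infty(D_k)$ with $\chi_k=1$ on $D_{k+1}$ and $\|\chi_k\|_{r+1}\le K^C$. Starting from $f_0=e^h\phi$, put
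\[
v_k=P(\chi_kf_k),\qquad f_{k+1}=f_k-\dbar v_k+v_k\dbar h.
\]
Then $e^{-h}f_{k+1}=e^{-h}f_k-\dbar(e^{-h}v_k)$ is closed by Lemma~\ref{Lem::Comm}~\ref{Item::Comm::Square}. Thus $\dbar f_k=\dbar h\wedge f_k$ for all $k$, and \eqref{Eqn::PM} gives
\[
f_{k+1}=Q\big((\dbar\chi_k+\chi_k\dbar h)\wedge f_k\big)+S(\chi_kf_k)+v_k\dbar h\qquad\text{on }D_{k+1}.
\]
Hence $\|v_k\|_{s+1/2}+\|f_{k+1}\|_{\min(s+1/8,r),D_{k+1}}\le K^C\|f_k\|_{s,D_k}$ for each $0\le s\le r$. Take $v=\sum_{k<m}v_k$.
\end{proof}

\section{Solving $\dbar_b$ on Compact Models}\label{Section::Compact}

Let $\Sigma$ be the unit sphere of $\C^{n+1}$, viewed as a circle bundle over $\Pb^n$. By a $(0,q)$-form on $\Sigma$ we mean a section of the pullback of $\wedge^{0,q}\Pb^n$. Over an affine chart we use the coordinates
\[
\C^n\times(\R/2\pi\Z)\ni(z,t)\mapsto e^{it}(1,z)/\sqrt{1+|z|^2}.
\]
For a complex function $\Psi(z)$ let $Y^\Psi$ be the frame $\partial_{\bar z_\alpha}-i(\partial_{\bar z_\alpha}\Psi)\partial_t$. It annihilates $z$ and $t+i\Psi$, and its Levi matrix is twice the complex Hessian of $\re\Psi$. The standard structure of $\Sigma$ is $Y^{\varphi_0}$, where $\varphi_0=\frac12\log(1+|z|^2)$.

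Fix $R_0\ge4$. An \textit{$A$-model} is a frame $Y$ on $\C^n\times(\R/2\pi\Z)$ that is $A$-admissible for $|z|<R_0+1$ and equals $Y^{\varphi_0}$ for $|z|\ge R_0$. The operator $\dbar_Y$ is then defined on all of $\Sigma$.

\begin{prop}\label{Prop::Compact}
Let $\Psi\in\Co^{3/2}_\loc(\C^n)$ be such that $\Psi-\varphi_0$ is constant for $|z|\ge R_0$ and $Y^\Psi$ is an $A$-model. There are $\eta_0,C>0$ with the following property. Let $Y$ be an $A$-model with $\|Y-Y^\Psi\|_0\le\eta_0$. Then every $(0,1)$-form $g\in\Co^{1/4}(\Sigma)$ with $\dbar_Yg\in\Co^{-1/4}$ can be written as $g=\dbar_Yv+e$, where
\[
\|e\|_{1/4}\le C\|\dbar_Yg\|_{-1/4},\qquad\|v\|_{3/4}\le C\big(\|g\|_{1/4}+\|\dbar_Yg\|_{-1/4}\big).
\]
\end{prop}

\begin{proof}
Write $\dbar=\dbar_Y$, and write $\dbar_0$ for the operator of $Y^\Psi$. Apply Proposition~\ref{Prop::PM} with $r=1$ to each member of a fixed partition of unity on $\Sigma$, using the other affine charts where $|z|>R_0$. We may multiply the local operators on both sides by larger cutoffs. The commutator terms so produced gain half a derivative and go into the remainder. Summing, we get
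\[
g=\dbar Pg+Q\dbar g+Sg\qquad\text{on }\Sigma,
\]
where $P,Q$ gain $\frac12$ derivative and $S:\Co^{1/4}\to\Co^{3/8}$, uniformly in $Y$. If $g$ is as in the statement, then $\dbar Pg$ is continuous, hence closed by Lemma~\ref{Lem::Comm}~\ref{Item::Comm::Square}. Therefore
\begin{equation}\label{Eqn::DS}
\dbar Sg=(1-\dbar Q)\dbar g.
\end{equation}

Forms of weight $k\in\Z$ under the circle action are forms on $\Pb^n$ with values in $\mathcal O(k)$. On them $\dbar_0$ is the Dolbeault operator conjugated by $e^{k(\Psi-\varphi_0)}$, which is a $\Co^{3/2}$ function on $\Pb^n$. Since $n\ge2$, we have $H^1(\Pb^n,\mathcal O(k))=0$ for all $k$. So Hodge theory gives, in each weight, a homotopy formula on $(0,1)$-forms whose operators gain one derivative. Let $\Pi_N$ be the $N$-th Fej\'er mean for the circle action. Combining the weights $|k|<N$, we obtain
\[
\Pi_N=\dbar_0P_N+Q_N\dbar_0,\qquad P_N:\Co^{1/4}\to\Co^{5/4},\quad Q_N:\Co^{-3/4}\to\Co^{1/4}.
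\]
Put
\[
S_N=1-\dbar P_N-Q_N\dbar=(1-\Pi_N)+(\dbar_0-\dbar)P_N+Q_N(\dbar_0-\dbar).
\]
Interpolation gives $\|Y-Y^\Psi\|_{7/8}\lesssim\eta_0^{1/8}$. By \ref{Item::Space::Prod} it follows that
\[
\|S_Nf\|_{1/4}\le\big(CN^{-1/8}+C_N\eta_0^{1/8}\big)\|f\|_{3/8}.
\]
Choose first $N$ and then $\eta_0$ so that $S'=S_NS$ has norm at most $\frac12$ on $\Co^{1/4}$. By \eqref{Eqn::DS},
\begin{equation}\label{Eqn::Small}
(1-S')g=\dbar P'g+Q'\dbar g,\qquad P'=P+P_NS,\quad Q'=Q+Q_N(1-\dbar Q).
\end{equation}
Here $P':\Co^{1/4}\to\Co^{3/4}$ and $Q':\Co^{-1/4}\to\Co^{1/4}$ are uniformly bounded.

Let $\mathcal Z$ be the closed subspace of $\dbar$-closed forms in $\Co^{1/4}$, and let $T=(1-S')^{-1}$. By \eqref{Eqn::Small}, $\dbar P'g$ lies in $\Co^{1/4}$, hence in $\mathcal Z$. Applying this to closed forms shows that $S'$ and $T$ preserve $\mathcal Z$, and that $f=\dbar P'Tf$ for every $f\in\mathcal Z$. Now put $e=TQ'\dbar g$. Then $g-e=T\dbar P'g\in\mathcal Z$, and we may take $v=P'T(g-e)$.
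\end{proof}

\section{Normalization and Gluing of Approximate Embeddings}\label{Section::Glue}

We now turn to the structure of Theorem~\ref{Thm::Main}.

\begin{lem}\label{Lem::Normal}
There are constants $A\ge1$ and $R_0\ge4$, a function $\Psi=\Psi_c+\Psi_1$ on $\C^n$, and a holomorphic polynomial $H$ on $\C^{n+1}$, with the following properties.
\begin{enumerate}[(i)]
\item\label{Item::Normal::Psi} $Y^\Psi$ is an $A$-model. The function $\Psi_c\in\Co^{r+1}$ is supported in $\{|z|<3\}$. The function $\Psi_1$ is smooth and vanishes for $|z|\le1$, and $\Psi_1-\varphi_0$ is constant for $|z|\ge R_0$.
\item\label{Item::Normal::X} There are smooth coordinates centered at $p$ in which $T^{0,1}M$ is spanned on $U_2$ by an $A$-admissible frame $X$. The frame extends to $\R^{2n+1}$ with $\|X\|_r+\|\nabla X\|_0\le A$. The coordinates can be chosen so that $\|X-Y^\Psi\|_{0,U_1}$ is arbitrarily small and $U_2$ corresponds to an arbitrarily small neighborhood of $p$.
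\item\label{Item::Normal::H} The map $Z^0=(z,t+i\Psi(z))$ satisfies $\re H(Z^0(0))=2$, and $\re H(Z^0)\le-1$ on $U_{3/4}\setminus U_{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with an admissible frame whose coefficients $(a,b)$ vanish at $p=0$. A nonisotropic dilation turns the coefficients and the Levi matrix into
\[
a(\eps z,\eps^2t),\qquad\eps^{-1}b(\eps z,\eps^2t),\qquad\ell(\eps z,\eps^2t).
\]
As $\eps\to0$, the coefficients stay bounded in the Lipschitz and $\Co^r$ norms on every compact set. Along a subsequence they converge locally uniformly to $(0,b^0(z))$, with $b^0$ locally Lipschitz and $\Co^r$, and their gradients converge weak-$*$. The commutation relations and the Levi matrix are linear in the gradient. Hence $\dbar b^0=0$, and the Levi matrix of the limit is bounded from below by a positive constant. Solve $\dbar\Psi^0=ib^0$ on $\{|z|<4\}$ with $\Psi^0(0)=0$. By elliptic regularity $\Psi^0\in\Co^{r+1}_\loc$, and the limit frame is $Y^{\Psi^0}$.

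Let $\Psi_1=\mu(\varphi_0)$, where $\mu$ is smooth and convex, vanishes exactly on $(-\infty,\frac12\log2]$, and has slope $1$ for large arguments. Then $\Psi_1$ is plurisubharmonic, and strictly so for $|z|>1$. Let $\Psi_c=\kappa\chi\Psi^0$, where $\chi\in C_c^\infty(\{|z|<3\})$ equals $1$ for $|z|\le2$ and $\kappa>0$ is small. The form $\dbar\Psi_c$ is Lipschitz, and the complex Hessian of $\re\Psi$ is bounded from below by a positive constant on each compact set. This gives \ref{Item::Normal::Psi}. Taking $\kappa t$ as the new last coordinate multiplies $b^0$ by $\kappa$. This gives \ref{Item::Normal::X}, after cutting off the coefficients away from $\overline{U_2}$.

For a small $c>0$ and a much smaller $c'>0$, the function
\[
\psi(z,w)=\re\Psi(z)-c|z|^2-\im w-c'\re(w^2)
\]
is continuous and plurisubharmonic on $\{|z|<1\}\times\C$. Since $|\Psi(z)|\lesssim|z|$,
\[
\psi(Z^0(z,t))\le-\tfrac c2|z|^2-c'(t-\im\Psi(z))^2<0=\psi(0)\qquad\text{on }U_1\setminus\{0\}.
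\]
In a pseudoconvex open set, the plurisubharmonic hull of a compact set equals its holomorphic hull \cite[Theorem~4.3.4]{Hor90}. So some holomorphic function on $\{|z|<1\}\times\C$ has larger modulus at $0$ than anywhere on $Z^0(\overline{U_{3/4}}\setminus U_{1/2})$. Approximating it by a polynomial and composing with an affine map of $\C$ gives \ref{Item::Normal::H}.
\end{proof}

We keep this notation from now on, and write $\dbar=\dbar_X$. We cut off $Z^0$ away from $\overline{U_1}$, so that $Z^0\in\Co^{r+1}(\R^{2n+1})$. Fix $\eta_1>0$ so small that every map $W$ with $|W-Z^0|+|\nabla W-\nabla Z^0|\le2\eta_1$ on an open subset of $U_1$ has the following properties there: $|H(W)-H(Z^0)|\le\frac14$, the matrix $\partial'W$ has a uniformly bounded inverse, and the matrix $Y(W)=-(\partial'W)^{-1}\partial_{\bar z}W$ satisfies the bound on $a$ in Definition~\ref{Defn::Frame}.

If $W$ is smooth, then $Y(W)$ is the unique frame annihilating $W$. Its fields commute, because their brackets annihilate $W$ and have no $\partial_{\bar z}$ component. For any frame $\tilde Y$ we have $Y(W)-\tilde Y=-(\partial'W)^{-1}\tilde YW$, so
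\begin{equation}\label{Eqn::Correct}
|Y(W)-\tilde Y|\lesssim|\tilde YW|,\qquad|\nabla(Y(W)-\tilde Y)|\lesssim|\nabla(\tilde YW)|+|\nabla^2W||\tilde YW|.
\end{equation}

Given a constant $B$, call $Z:\R^{2n+1}\to\C^{n+1}$ \textit{good} if $\|Z\|_{r+1/2}\le B$ and $\|Z-Z^0\|_{C^1}\le\eta_1$.

\begin{lem}\label{Lem::Glue}
There are $\delta_0,C_0>0$, depending only on $n,r,A,B,\Psi$, such that the following hold for $0<\delta<\delta_0$ and open $\Omega\subset U_{3/4}$.
\begin{enumerate}[(i)]
\item\label{Item::Glue::Moll} Suppose $Z$ is good and $|\dbar Z|\le\delta^{3/2}$ on the $\delta$-neighborhood of $\Omega$. Then $W=\Mc_\delta Z$ satisfies
\begin{equation}\label{Eqn::Adapted}
Y(W)\text{ is }2A\text{-admissible on }\Omega,\qquad|Y(W)-X|\le C_0\delta\text{ on }\Omega.
\end{equation}
\item\label{Item::Glue::Glue} Let $Z,Z'$ be good with $\|Z-Z'\|_{C^1}\le\delta$, and let $\delta^{5/4}\le\delta'\le\delta$. Suppose that $W=\Mc_\delta Z$ and $W'=\Mc_{\delta'}Z'$ both satisfy \eqref{Eqn::Adapted}. Let $\chi\in C_c^\infty(\Omega;[0,1])$ with $\|\chi\|_{C^2}\le\delta^{-1/8}$, and put $W''=W+\chi(W'-W)$. Then on $\Omega$ the frame $Y(W'')$ is $3A$-admissible and $|Y(W'')-X|\le\delta^{1/2}$.
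\end{enumerate}
\end{lem}

\begin{proof}
\ref{Item::Glue::Moll} Let $\tilde Y=\Mc_\delta X$ and let $c$ be the coefficient matrix of $X$. Then
\[
\tilde YW=\Mc_\delta(XZ)+\big[(\Mc_\delta c)(\Mc_\delta\partial'Z)-\Mc_\delta(c\,\partial'Z)\big].
\]
The bracket does not change if constants are subtracted from $c$ and $\partial'Z$. On a ball of radius $\delta$ these oscillate by $O(\delta)$ and $O(\delta^{1/2})$ respectively. Hence $|\tilde YW|\lesssim\delta^{3/2}$ and $|\nabla(\tilde YW)|\lesssim\delta^{1/2}$. Since $|\nabla^2W|\lesssim\delta^{-1/2}$, \eqref{Eqn::Correct} shows that $Y(W)-\tilde Y$ is $O(\delta^{3/2})$ with gradient $O(\delta^{1/2})$. Finally $|\tilde Y-X|\lesssim\delta$, and the Levi matrix of $\tilde Y$ is the mollified Levi matrix of $X$ up to $O(\delta)$.

\ref{Item::Glue::Glue} Let $Y=Y(W)$, $Y'=Y(W')$ and $\tilde Y=Y+\chi(Y'-Y)$. Since $YW=Y'W'=0$,
\[
\tilde YW''=(\tilde Y\chi)(W'-W)-\chi(1-\chi)(Y'-Y)(W'-W).
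\]
We have $|Y'-Y|+|W'-W|\lesssim\delta$ and $|\nabla(W'-W)|\lesssim\delta^{1/2}$. The second derivatives of $W,W',W''$ are $O(\delta^{-5/8})$. Hence $|\tilde YW''|\lesssim\delta^{7/8}$ and $|\nabla(\tilde YW'')|\lesssim\delta^{3/8}$. By \eqref{Eqn::Correct}, $Y(W'')-\tilde Y$ is $O(\delta^{7/8})$ with gradient $O(\delta^{1/4})$. Up to $O(\delta^{7/8})$, the gradient and the Levi matrix of $\tilde Y$ are convex combinations of those of $Y$ and $Y'$. The claim follows for small $\delta_0$.
\end{proof}

\section{A Weighted Estimate on Local Domains}\label{Section::Weight}

Let $\eta_0$ be given by Proposition~\ref{Prop::Compact}, applied with $3A$ in place of $A$. We use the sequences
\[
\tau_j=j^2,\qquad\sigma_j=4j^{-3/2},\qquad\eps_j=\exp(-j^{3/2}),\qquad\delta_j=\eps_j^{1/2}.
\]
Note that $e^{Cj}\eps_j^c\to0$ for all $C,c>0$. In this section and the next, constants are independent of $j$ and of the choice of coordinates in Lemma~\ref{Lem::Normal}~\ref{Item::Normal::X}.

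For a good map $Z$ and $0\le s\le\frac12$ put
\begin{equation}\label{Eqn::Domains}
h=H(Z)-s,\qquad D(\kappa)=\{x\in U_{3/4}:\re h(x)>\kappa\},\quad\kappa\ge0.
\end{equation}
We have $\re h\le-\frac34$ on $U_{3/4}\setminus U_{1/2}$, so $D(\kappa)\subset U_{1/2}$. Since $h$ is uniformly Lipschitz, $\dist(D(\kappa'),D(\kappa)^c)\gtrsim\kappa'-\kappa$ for $0\le\kappa<\kappa'\le1$.

\begin{prop}\label{Prop::Step}
Let $j$ be large, and let $Z,h,D(\kappa)$ be as above. Suppose that $\|e^{\tau_jh}\dbar Z\|_{r,D(0)}\le\eps_j$. Suppose also that there is a $3A$-model $Y$ with $\|Y-Y^\Psi\|_0\le\eta_0$ and $|Y-X|\le C_0\delta_j$ on $D(0)$.

Then for every $\dbar$-closed $(0,1)$-form $\phi$ on $D(0)$ with $\|e^{\tau_jh}\phi\|_{r,D(0)}\le\eps_j$ there is a function $u$ on $\R^{2n+1}$ such that
\[
\|u\|_{r+1/2}\le e^{Cj}\eps_j,\qquad\|e^{\tau_{j+1}h}(\phi-\dbar u)\|_{r,D(3/\tau_j)}\le j^C\eps_j.
\]
\end{prop}

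The point is that raising the weight costs only the factor $j^C$ in the second estimate.

\begin{proof}
Write $\tau=\tau_{j+1}$, $\eps=\eps_j$, $\delta=\delta_j$ and $D^k=D(k/\tau_j)$. Let $F$ be a smooth function on $\C$, bounded with all its derivatives, such that $F(w)=e^{-w}$ for $\re w\ge0$. By \ref{Item::Space::Prod} and \ref{Item::Space::Comp},
\[
\|e^{(\tau-\tau_j)h}\|_r\le e^{Cj},\qquad\|F(\tau_jh)\|_{r+1/2}+\|F(\tau h)\|_{r+1/2}\le j^C.
\]
Since $\dbar h=H'(Z)\dbar Z$, it follows that $\|\dbar h\|_{r,D^0}\le j^C\eps$.

\textit{Step 1: solving on the model.} Take $\chi\in C_c^\infty(D^1)$ with $\chi=1$ on $D^2$ and $\|\chi\|_{r+1}\le j^C$. Put $g=\chi e^{\tau h}\phi$. Then $\|g\|_r\le e^{Cj}\eps$ and
\[
\dbar g=e^{(\tau-\tau_j)h}\,\dbar\chi\wedge e^{\tau_jh}\phi+\tau\,\dbar h\wedge g.
\]
On the support of $\dbar\chi$ we have $\re h\le2/\tau_j$, so $|e^{(\tau-\tau_j)h}|\lesssim1$ there. The last term is at most $e^{Cj}\eps^2$. Hence $\|\dbar g\|_0\le j^C\eps$.

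Take $\tilde\chi\in C_c^\infty(D^0)$ equal to $1$ on $D^1$, with $\|\tilde\chi\|_{C^1}\le j^C$. Interpolation between the sup norm and the Lipschitz norm gives $\|\tilde\chi(Y-X)\|_{1/2}\le j^C\delta^{1/2}$. By \ref{Item::Space::Prod},
\[
\|\dbar_Yg\|_{-1/4}\lesssim\|\dbar g\|_0+j^C\delta^{1/2}\|g\|_{3/4}\le j^C\eps.
\]
Regard $g$ as a form on $\Sigma$ and apply Proposition~\ref{Prop::Compact}. After cutting off outside $U_{3/4}$, we get $v$ and $e$ on $\R^{2n+1}$ with
\[
g=\dbar_Yv+e\text{ on }U_{3/4},\qquad\|e\|_0\le j^C\eps,\qquad\|v\|_{3/4}+\|g\|_{1/4}\le e^{C_1j}\eps
\]
for some constant $C_1\ge1$.

\textit{Step 2: returning to $X$.} Put $\theta=e^{-4C_1j}$ and $v_1=\Mc_\theta v$, so that $\|v_1\|_{r+1}\le e^{Cj}\eps$. On $D^2$,
\[
g-\dbar v_1=(g-\Mc_\theta g)+\Mc_\theta e+[\Mc_\theta,\dbar_Y]v+(\dbar_Y-\dbar)v_1.
\]
The first and third terms are $O(\theta^{1/4}e^{C_1j}\eps)=O(\eps)$, by Lemma~\ref{Lem::Comm}~\ref{Item::Comm::Basic} for the third. The second is at most $j^C\eps$, and the fourth is at most $\delta e^{Cj}\eps\le\eps$. The form $\phi_1=\phi-\dbar(e^{-\tau h}v_1)$ is closed on $D^2$, where
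\[
e^{\tau h}\phi_1=g-\dbar v_1+\tau v_1\dbar h.
\]
Therefore
\[
\|e^{\tau h}\phi_1\|_{0,D^2}\le j^C\eps,\qquad\|e^{\tau h}\phi_1\|_{r,D^2}\le e^{Cj}\eps.
\]

\textit{Step 3: recovering regularity.} Apply Corollary~\ref{Cor::Smooth} to $\phi_1$ on $D^3\subset D^2$, with the weight $\tau h$ and $K=j^C$. We get $v_2$ with $\|v_2\|_{r+1/2}\le e^{Cj}\eps$ and
\[
\big\|e^{\tau h}\big(\phi_1-\dbar(e^{-\tau h}v_2)\big)\big\|_{r,D^3}\le j^C\eps.
\]
Take $u=F(\tau h)(v_1+v_2)$.
\end{proof}

\section{Proof of the Theorem}\label{Section::Proof}

\begin{proof}[Proof of Theorem~\ref{Thm::Main}]
We choose the constant $B$ first, then a large integer $j_0$, and finally the coordinates of Lemma~\ref{Lem::Normal}~\ref{Item::Normal::X}. We require $\sum_{j\ge j_0}\sigma_j\le\frac12$, and put $s_j=\sum_{j_0\le i<j}\sigma_i$.

For $j\ge j_0$ we construct maps $Z_j$ and $3A$-models $Y_j$. Define $h_j$ and $D_j(\kappa)$ by \eqref{Eqn::Domains} with $Z=Z_j$ and $s=s_j$. The construction will ensure the following.
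\begin{enumerate}[(a)]
\item\label{Item::Ind::Good} $Z_j$ is good.
\item\label{Item::Ind::Err} $\|e^{\tau_jh_j}\dbar Z_j\|_{r,D_j(0)}\le\eps_j$.
\item\label{Item::Ind::Model} $\|Y_j-Y^\Psi\|_0\le\eta_0$. On $D_j(0)$ we have $Y_j=Y(W_j)$, where $W_j=\Mc_{\delta_j}Z_j$, and \eqref{Eqn::Adapted} holds there for $W_j$ with $\delta=\delta_j$.
\end{enumerate}

\textit{The first step.} On $U_1$ we have $\dbar Z^0=(X-Y^\Psi)Z^0$. On $U_{7/8}$ this form is uniformly bounded in $\Co^r$. As $\|X-Y^\Psi\|_{0,U_1}\to0$ it tends to zero in sup norm, hence in $\Co^{3/4}$. Apply Corollary~\ref{Cor::Smooth} to each component, with $h=0$, $D=U_{7/8}$ and $D'=U_{3/4}$. We get a map $Z_{j_0}=Z^0-v$ with
\[
\|Z_{j_0}\|_{r+1/2}\le B-1,\qquad\|Z_{j_0}-Z^0\|_{5/4}\to0,\qquad\|\dbar Z_{j_0}\|_{r,U_{3/4}}\to0.
\]
Here $B\ge\|Z^0\|_{r+1/2}$ is a constant independent of $j_0$ and of the coordinates, and this fixes $B$. Once $j_0$ is given, we choose the coordinates so that \ref{Item::Ind::Err} holds for $j=j_0$ and, with $\delta=\delta_{j_0}$,
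\[
\|Z_{j_0}-Z^0\|_{C^1}\le\delta,\qquad|\dbar Z^0|+|\dbar Z_{j_0}|\le\delta^{3/2}\text{ on }U_{3/4},\qquad\|X-Y^\Psi\|_{0,U_1}\le\eta_0/2.
\]

Let $\Psi_\delta=\Mc_\delta\Psi_c+\Psi_1$. For small $\delta$, the frame $Y^{\Psi_\delta}$ is a $2A$-model within $\eta_0$ of $Y^\Psi$. It equals $Y(\Mc_\delta Z^0)$ on $U_{3/4}$. By Lemma~\ref{Lem::Glue}~\ref{Item::Glue::Moll}, both $\Mc_\delta Z^0$ and $W_{j_0}$ satisfy \eqref{Eqn::Adapted} on $U_{2/3}$. Glue them by Lemma~\ref{Lem::Glue}~\ref{Item::Glue::Glue}, using a fixed cutoff in $C_c^\infty(U_{2/3})$ that equals $1$ on $U_{1/2}$. Extending the resulting frame by $Y^{\Psi_\delta}$ gives a model $Y_{j_0}$ satisfying \ref{Item::Ind::Model}.

\textit{The inductive step.} Apply Proposition~\ref{Prop::Step} to the components of $\dbar Z_j$. This gives a map $u_j$, and we put $Z_{j+1}=Z_j-u_j$. For large $j_0$,
\begin{equation}\label{Eqn::Increment}
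\|Z_{j+1}-Z_j\|_{r+1/2}\le\eps_j^{3/4}.
\end{equation}
The sum of these bounds over $j\ge j_0$ is small, so \ref{Item::Ind::Good} persists.

Next, $h_{j+1}=h_j-\sigma_j+k_j$ with $\|k_j\|_{r+1/2}\lesssim\eps_j^{3/4}$. Thus $\|e^{\tau_{j+1}k_j}\|_r\lesssim1$ and
\[
D_{j+1}(0)\subset D_j(\sigma_j/2)\subset D_j(5/\tau_j).
\]
Since $\tau_{j+1}\sigma_j\ge4\sqrt j$ and $\eps_{j+1}\ge e^{-2\sqrt j}\eps_j$, Proposition~\ref{Prop::Step} gives
\begin{equation}\label{Eqn::Gain}
\|e^{\tau_{j+1}h_{j+1}}\dbar Z_{j+1}\|_{r,D_{j+1}(0)}\le Ce^{-\tau_{j+1}\sigma_j}j^C\eps_j\le\eps_{j+1}.
\end{equation}
This is \ref{Item::Ind::Err} for $j+1$.

It remains to improve the model. On $D_j(3/\tau_j)$ we have $|\dbar Z_{j+1}|\le j^C\eps_j\le\delta_{j+1}^{3/2}$. By Lemma~\ref{Lem::Glue}~\ref{Item::Glue::Moll}, $W_{j+1}$ satisfies \eqref{Eqn::Adapted} with $\delta=\delta_{j+1}$ on $\Omega=D_j(4/\tau_j)$. Choose $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $D_j(5/\tau_j)$, with $\|\chi\|_{C^2}\le j^C\le\delta_j^{-1/8}$. We have $\delta_j^{5/4}\le\delta_{j+1}\le\delta_j$, and $\|Z_{j+1}-Z_j\|_{C^1}\le\delta_j$ by \eqref{Eqn::Increment}. So Lemma~\ref{Lem::Glue}~\ref{Item::Glue::Glue} applies to $W_j$ and $W_{j+1}$. Define
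\[
Y_{j+1}=Y\big(W_j+\chi(W_{j+1}-W_j)\big)\text{ on }\Omega,\qquad Y_{j+1}=Y_j\text{ outside }\supp\chi.
\]
The two definitions agree where both apply, and $Y_{j+1}$ is a $3A$-model. On $\Omega$ we have $|Y_{j+1}-Y^\Psi|\le\delta_j^{1/2}+\eta_0/2\le\eta_0$. On $D_{j+1}(0)$ we have $Y_{j+1}=Y(W_{j+1})$. This proves \ref{Item::Ind::Model} for $j+1$.

\textit{The limit.} By \eqref{Eqn::Increment}, $Z_j$ converges in $\Co^{r+1/2}$ to a good map $Z$. By Lemma~\ref{Lem::Normal}~\ref{Item::Normal::H}, the set $V=\{x\in U_{1/2}:\re H(Z^0(x))>1\}$ is a neighborhood of $0$. It lies in every $D_j(0)$, because $\re h_j>1-\frac14-\frac12$ on $V$. By \ref{Item::Ind::Err}, $|\dbar Z_j|\lesssim\eps_j$ on $V$, so $\dbar Z=0$ there. Since $\partial'Z$ is invertible, $\ker dZ$ is exactly the span of $X_1,\dots,X_n$. This span contains no nonzero real vector. Hence $Z$ is an immersion, and an embedding near $0$. This proves \ref{Item::Main::Emb}.

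For \ref{Item::Main::Solve}, choose the coordinates so that $f$ is defined on $U_2$. Multiplying $f$ by a small constant, we may assume $\|e^{\tau_jh_j}f\|_{r,D_j(0)}\le\eps_j$ for $j=j_0$. Put $f_{j_0}=f$. Given $f_j$, let $w_j$ be the function that Proposition~\ref{Prop::Step} provides for $\phi=f_j$, and put $f_{j+1}=f_j-\dbar w_j$. The computation \eqref{Eqn::Gain} shows that $\|e^{\tau_jh_j}f_j\|_{r,D_j(0)}\le\eps_j$ for all $j$. So $u=\sum_jw_j$ converges in $\Co^{r+1/2}$ and $\dbar u=f$ on $V$.
\end{proof}

\appendix
\section{Function Spaces and Commutators}\label{Section::Space}

Fix a smooth function $\varphi$ on $\R^{2n+1}$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Let $\Delta_0$ be the Fourier multiplier $\varphi$, and for $j\ge1$ let $\Delta_j$ be the multiplier $\varphi(2^{-j}\cdot)-\varphi(2^{1-j}\cdot)$. Put $\tilde\Delta_j=\sum_{|k-j|\le2}\Delta_k$. The space $\Co^s$ is defined by the norm $\sup_j2^{js}\|\Delta_jf\|_0$. For positive noninteger $s$ it is the usual H\"older space. For integers $m\ge1$ it contains $C^{m-1,1}$. On $\Sigma$ it is defined through a partition of unity. We use the following standard facts, see \cite{Tri83} and \cite[Chapter~2]{BCD11}.
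\begin{enumerate}[label=(F\arabic*)]
\item\label{Item::Space::LP} If $s\ne0$ and $\|f_j\|_0\le2^{-js}$, then $\|\sum_j\tilde\Delta_jf_j\|_s\lesssim1$.
\item\label{Item::Space::Prod} $\|fg\|_s\lesssim\|f\|_\sigma\|g\|_s$ if $\sigma>|s|$ or $\sigma=s>0$.
\item\label{Item::Space::Comp} If $F$ is smooth and bounded with all its derivatives, and $s>0$, then $\|F(f)\|_s\lesssim(1+\|f\|_s)^{C}$ with $C$ depending only on $s$.
\item $\|f\|_{\theta s}\lesssim\|f\|_0^{1-\theta}\|f\|_s^\theta$ for $s>0$ and $0<\theta<1$.
\end{enumerate}

\begin{lem}\label{Lem::Comm}
Let $X$ be a frame on $\R^{2n+1}$ with $\|X\|_r+\|\nabla X\|_0\le A$, where $r\ge1$, and let $\dbar=\dbar_X$.
\begin{enumerate}[(i)]
\item\label{Item::Comm::Basic} $[\dbar,\Delta_j]$ and $[\dbar,\tilde\Delta_j]$ are uniformly bounded in sup norm. Moreover $\|[\dbar,\Mc_\delta]g\|_0\lesssim\delta^s\|g\|_s$ for $0<s<1$.
\item\label{Item::Comm::LP} $\|[\dbar,\Delta_j]g\|_0\lesssim2^{-js}\|g\|_s$ for $0\le s<r$.
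\item\label{Item::Comm::Square} Suppose the fields $X_\alpha$ commute on an open set $\Omega$. If $v$ is a locally H\"older continuous function on $\Omega$ and $\dbar v$ is continuous, then $\dbar\dbar v=0$ on $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
For a Schwartz kernel $K$, a Lipschitz function $c$ and a coordinate derivative $\partial$,
\[
c\,\partial(K*g)(x)-K*(c\,\partial g)(x)=\int\big\{(c(x)-c(y))(\partial K)(x-y)+K(x-y)\partial c(y)\big\}g(y)\,dy.
\]
This gives the first part of \ref{Item::Comm::Basic}. The left side vanishes for constant $g$, so we may replace $g(y)$ by $g(y)-g(x)$. This gives the second part.

For \ref{Item::Comm::LP} we may assume $s>0$ and $j\ge4$. Let $g'=\sum_{k\le j-4}\Delta_kg$. Part \ref{Item::Comm::Basic} takes care of $g-g'$. We have $\Delta_jg'=0$ and $\Delta_j(c\,\partial g')=\Delta_j(\tilde\Delta_jc\cdot\partial g')$. The latter is bounded by a constant times $2^{-jr}\sum_{k\le j}2^{k(1-s)}\|g\|_s\lesssim2^{-js}\|g\|_s$.

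For \ref{Item::Comm::Square}, we have $\dbar\dbar\Mc_\delta v=0$ almost everywhere, and $\dbar\Mc_\delta v\to\dbar v$ locally uniformly by \ref{Item::Comm::Basic}. The operator $\dbar$ is continuous from locally uniform convergence to distributions.
\end{proof}

\section{Optimality of the Exponent}\label{Section::Sharp}

\begin{proof}[Proof of Theorem~\ref{Thm::Sharp}]
Let $\lambda_k=2^k$ and $X^0_\alpha=\partial_{\bar z_\alpha}-iz_\alpha\partial_t$. For a small $\eps>0$ put
\[
X_\alpha=X^0_\alpha+\eps z_\alpha\sum_{k\ge1}k^{-2}\lambda_k^{1/2-r}e^{-\lambda_k|z|^2-i\lambda_kt}\,\partial_t.
\]
The derivatives of order $l$ of the $k$-th term, including the factor $z_\alpha$, are $O(k^{-2}\lambda_k^{l-r})$. So the coefficients are in $C^1\cap\Co^r$, and in $C^r$ if $r$ is an integer. Fields of the form $\partial_{\bar z_\alpha}+z_\alpha\beta(|z|^2,t)\partial_t$ with smooth $\beta$ commute. Passing to the limit in $C^1$ shows that the $X_\alpha$ commute. For small $\eps$ the frame is $C^1$ close to $X^0$ near $0$, so it is strongly pseudoconvex.

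Suppose there is a CR embedding of class $\Co^\sigma$ near $0$, with $\sigma>r+\frac12$. A multiple $u$ of one of its components satisfies $X_1u=0$ and $\re\partial_tu\ge1$ near $0$. Take nonnegative $\mu,\nu\in C_c^\infty(\R)$ with small supports and $\mu(0),\nu(0)>0$. For $\lambda=\lambda_k$ large, put
\[
\Phi=\bar z_1\,\mu(\lambda|z|^2)\,\nu(t)\,e^{i\lambda t}.
\]
Integrating $\Phi X_1u=0$ gives
\[
\int u\,X_1^0\Phi=\eps\sum_ll^{-2}\lambda_l^{1/2-r}I_l,\qquad I_l=\int|z_1|^2e^{-\lambda_l|z|^2}\mu(\lambda|z|^2)\nu(t)\,\partial_tu\;e^{i(\lambda-\lambda_l)t}.
\]
The function $e^{-i\lambda t}X_1^0\Phi$ is supported in $\{|z|\lesssim\lambda^{-1/2}\}$, and it is bounded with all its $t$-derivatives, uniformly in $\lambda$. Since $u$ is $\Co^\sigma$ in $t$, the left side is $O(\lambda^{-n-\sigma})$. For $l\ne k$ we have $|\lambda-\lambda_l|\ge\lambda/2$, and $\partial_tu\in\Co^{\sigma-1}$ gives $|I_l|\lesssim\lambda^{-n-1}\lambda^{1-\sigma}$. On the other hand $\re I_k\gtrsim\lambda^{-n-1}$. Therefore $k^{-2}\lambda_k^{-n-r-1/2}\lesssim\lambda_k^{-n-\sigma}$, which is false for large $k$.
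\end{proof}

\end{document}
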